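# Universality in Minimal Problems of Korkin–Zolotarev Kind

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local form of the polynomials of least deviation from zero in $L^p(\mu)$, $1\le p<\infty$, under a hypothesis on $\mu$ at a single point. Wherever $\mu$ has a finite positive derivative, these polynomials are asymptotically sine functions with equally spaced zeros. At jumps, power singularities and end points they approach entire functions which depend only on $p$ and the type of the point. The source of these results is an existence, uniqueness and continuity theorem for minimal entire functions, an $L^p$ counterpart of de Branges' inverse spectral theorem.

**§ 1.** To approximate by polynomials in the mean, one must choose an exponent $p\ge1$ and a mass distribution $\mu$ on the real axis. The simplest function on which this choice can be tested is $t^n$, and so one meets the following problem: *Find a real polynomial $P_n(t)=t^n+\cdots$ which makes the integral*
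$$\int|P_n(t)|^p\,d\mu(t)\tag{1}$$
*as small as possible.*

For $p=2$ the solutions are the orthogonal polynomials. For $p=1$ their zeros are the interpolation nodes which produce the best approximation to a large class of functions. The case $p=1$ was solved by Korkin and Zolotarev [1] for Lebesgue measure on an interval, and by Akhiezer [2] for two intervals. Akhiezer also pointed to what was missing: a treatment of arbitrary weights, and the asymptotic behaviour of $P_n$.

Much is now known about the minimum (1), and about $P_n$ away from the support, under Szegő's condition (see [3], [4]). Far less is known on the support itself when $p\ne2$. Kroó and Peherstorfer [5] obtained asymptotics there for positive weights on one interval with at least a Hölder continuous derivative. Levin and Lubinsky [6] found the local limit in a companion problem, described in § 2, for regular measures whose density satisfies a continuity condition. For the uniform norm without a weight, local limits were found by Lubinsky and by Buchecker and Eichinger (see [7]).

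For $p=2$, on the other hand, there is a complete theory. After Lubinsky's work [8], Eichinger, Lukić and Simanek [9] proved that the sine kernel and equal spacing of zeros appear at every point where $\mu$ has a finite positive derivative. Eichinger, Lukić and Woracek [10] treated points of power type and showed that their conditions are necessary for convergence of the kernels. Both papers rest on reproducing kernels, canonical systems and the inverse theorem of de Branges [11], none of which is available for $p\neq2$.

The aim of this paper is to establish universality for every $1\le p<\infty$ under the same local hypotheses. Nothing is assumed about $\mu$ away from the point considered, apart from compact support. In particular $\mu$ may have a singular part, and its density may vanish on a dense open set.

What replaces the Hilbert space is one property: the product of $P_n$ with the Cauchy integral of $|P_n|^{p-1}\operatorname{sgn}P_n$ maps the upper half-plane into itself. For $p=1$ this Cauchy integral is the one used in [1] and [2]. We shall show that, for a given measure, the entire functions with this property are completely classified by three real numbers. The plan of deducing universality from such a classification comes from [9] and [10], and the argument of § 5 is modelled on de Branges' proof of his ordering theorem.

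**§ 2.** We now formulate the problem and its solution precisely.

Throughout, $1/p+1/q=1$ and $z=x+iy$; zeroth powers are read as $1$. The measure $\mu$ is finite and positive, with compact infinite support. Convergence of analytic functions is always locally uniform.

A Borel function $h$ on $\mathbb R$ is *associated* with a real entire function $f$ if $fh=|f|^p$ and $|h|\le|f|^{p-1}$. Thus $h=|f|^{p-1}\operatorname{sgn}f$, except that for $p=1$ it is free in $[-1,1]$ at the zeros of $f$. A real polynomial $P\not\equiv0$ of degree at most $n$ is *extremal of order $n$* if some associated $h$ satisfies
$$\int hu\,d\mu=0\qquad\text{for all polynomials } u,\ \deg u\le n-2 .\tag{2}$$
By the usual duality for best approximation in $L^p$, every solution of the problem in § 1 satisfies (2), even for $\deg u\le n-1$.

Let $k$ be a real polynomial of degree at most $n$. The coefficient of $t^{n-1}$ in $(k(t)-k(z))/(t-z)$ does not depend on $z$, so (2) gives
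$$k(z)\int\frac{h\,d\mu}{t-z}=\int\frac{kh\,d\mu}{t-z}+\text{a real constant}.\tag{3}$$
For $k=P$ the right side has positive imaginary part in the upper half-plane. We carry this property over to entire functions.

A real measure $\eta$ is *tempered* if $\int(1+t^2)^{-N}d|\eta|<\infty$ for some integer $N\ge1$. A *Cauchy transform* of $\eta$ is any function
$$S(z)+(1+z^2)^N\int\frac{d\eta(t)}{(t-z)(1+t^2)^N},\tag{4}$$
where $S$ is a real polynomial. A change of $N$ affects only $S$.

Let $\sigma$ be a positive tempered measure. We call a real entire function $f$ *$\sigma$-minimal* if $\int|f|^p(1+t^2)^{-1}d\sigma<\infty$ and if, for some associated $h$ and some Cauchy transform $Q$ of $h\sigma$,
$$G=fQ\quad\text{has positive imaginary part for } y>0 .$$
(The measure $h\sigma$ is tempered by Hölder's inequality.) A minimal function is always taken together with its $h$, $Q$ and $G$. The number $\kappa=\operatorname{Im}G(i)$ is its *level*.

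We write $\sigma_k\to\sigma$ if the measures converge vaguely and $\sup_k\int(1+t^2)^{-N}d\sigma_k<\infty$ for some $N$.

For $p>1$ we call $\sigma$ *admissible* if its support has a finite accumulation point. For $p=1$ we require that $\sigma$ have no atoms and that its support be a line or a half-line. Some restriction for $p=1$ is to be expected, since a zero in a gap of the support can sometimes be moved freely [2].

**Theorem I.** *Let $\sigma$ be admissible, $\zeta\in\mathbb C\setminus\{0\}$ and $\kappa>0$. There is exactly one $\sigma$-minimal function $F$ of level $\kappa$ with $F(i)=\zeta$. If $\sigma_k\to\sigma$, and $f_k$ are $\sigma_k$-minimal functions with $f_k(i)\to\zeta$ whose levels tend to $\kappa$, then $f_k\to F$ in the whole plane.*

We say that $\mu$ is of *type $(\omega,c_+,c_-)$* at $x_0$, where $\omega>0$ and $c_++c_->0$, if there is a positive continuous function $m$ such that, as $r\to0$,
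$$\frac{m(rt)}{m(r)}\to t^\omega\ \ (t>0),\qquad\frac{\mu([x_0,x_0+r])}{m(r)}\to c_+,\qquad\frac{\mu([x_0-r,x_0])}{m(r)}\to c_- .\tag{5}$$

**Theorem II.** *To each $p$ and each type there belongs a continuous family $F_\theta$ of transcendental entire functions, with $F_\theta(i)=e^{i\theta}$ and with infinitely many zeros, all real and simple, which has the following property. If $\mu$ is of this type at $x_0$ and $P_n$ is extremal of order $n$, then for suitable $r_n\to0$*
$$\frac{P_n(x_0+r_nz)}{|P_n(x_0+ir_n)|}-F_{\theta_n}(z)\to0,\qquad\theta_n=\arg P_n(x_0+ir_n).\tag{6}$$
*If moreover $x_0$ is the least point of the support and $P_n$ minimizes (1), then for suitable $\rho_n\to0$*
$$P_n(x_0+\rho_nz)/P_n(x_0)\to J(z).\tag{7}$$
*Here $J$ is entire, depends only on $p$ and $\omega$, and has infinitely many zeros, all positive and simple.*

At ordinary points the limit and the scale can be named. For this we need the companion problem
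$$\lambda_n=\min\Big\{\int|R|^pd\mu:\ R\text{ real},\ \deg R\le n,\ R(x_0)=1\Big\},$$
with a minimizer $R_n$. We also need the minimum $E_p$ of $\int_{\mathbb R}|k|^pdt$ over entire functions $k$ of exponential type at most $\pi$ with $k(0)=1$. It is known that this minimum is attained by exactly one function $\varphi_p$ (see [6], [12]).

**Theorem III.** *Let the distribution function of $\mu$ have at $x_0$ a derivative $w$, $0<w<\infty$, and let $P_n$ be extremal of order $n$. For large $n$ there are adjacent zeros $x_n\le x_0<x_n+d_n$ of $P_n$. We have $d_n\to0$ and*
$$\frac{P_n(x_n+d_nz)}{d_nP_n'(x_n)}\to\frac{\sin\pi z}{\pi},\tag{8}$$
$$R_n\Big(x_0+\frac{\lambda_nz}{wE_p}\Big)\to\varphi_p(z),\tag{9}$$
$$d_n\sim\frac{\lambda_n}{wE_p}.\tag{10}$$

The hypothesis holds at almost every point where the density of $\mu$ is positive. For $p=2$ we have $E_2=1$ and $\varphi_2(z)=\sin\pi z/\pi z$, and we recover the zero spacing and the one-variable sine kernel limit of [9].

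The local law has a global consequence, which for $p=2$ follows from Remling's theorem [13].

**Theorem IV.** *Let $P_n$ minimize (1), and let $\nu$ be a weak limit point of the probability measures $\mathrm{const}\cdot|P_n|^p\mu$. Then the boundary values of $\int d\nu/(t-z)$ are purely imaginary at almost every point where $\mu'>0$. In particular, let the support of $\mu$ be $[-1,\alpha]\cup[\beta,1]$, with $\mu'>0$ almost everywhere on it. Then on this set*
$$d\nu=\frac{|t-\gamma|\,dt}{\pi\sqrt{(1-t^2)(t-\alpha)(t-\beta)}}\qquad\text{for some }\gamma\in[\alpha,\beta].\tag{11}$$

**§ 3.** We use two classical theorems.

*Krein's theorem* [14, Lecture 16]. Let an entire function $S$ be of bounded type, that is, a quotient of bounded analytic functions, in both the upper and the lower half-plane. Then $\int\log^+|S(t)|(1+t^2)^{-1}dt<\infty$, and $S$ has exponential type equal to the larger of the numbers $\limsup_{y\to\infty}y^{-1}\log|S(\pm iy)|$. In particular, if such an $S$ grows at most like a power on the imaginary axis, it is a polynomial, by the Phragmén–Lindelöf principle.

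*De Branges' lemma* [11, Lemma 8]. If $S_1,S_2$ are entire functions of exponential type zero and $\min(|S_1(z)|,|S_2(z)|)\le1/|y|$ everywhere, then one of them vanishes identically.

A Cauchy transform is of bounded type in both half-planes. If $C$ is a Cauchy transform of $\eta$, $f$ is real entire and $f\eta$ is tempered, then *$fC$ differs from each Cauchy transform of $f\eta$ by a real entire function*. Indeed, for every bounded interval $I$, the function $\int_I(f(t)-f(z))(t-z)^{-1}d\eta$ is entire. If $f$ is a polynomial, the difference is a polynomial.

Now let $f$ be $\sigma$-minimal. By the last remark and the Stieltjes inversion formula, the Herglotz representation of $G$ reads
$$G(z)=a+bz+\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)|f|^pd\sigma,\qquad\kappa=b+\int\frac{|f|^pd\sigma}{1+t^2},\tag{12}$$
with $a$ real and $b\ge0$. Hence $G(iy)/(iy)\to b$ as $y\to\infty$, and
$$\frac{\kappa y}{1+|z|^2}\le|G(z)|\le C\,\frac{1+|z|^2}{y}\qquad(y>0).\tag{13}$$

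Neither $f$ nor $Q$ vanishes off the real axis, and $f=G/Q$ is of bounded type. So $f$ has some exponential type $\tau$. Since $\log|f|$ is a difference of positive harmonic functions for $y>0$,
$$\log|f(iy)|=\tau y+o(y),\qquad\log|Q(iy)|=-\tau y+o(y)\qquad(y\to\infty).\tag{14}$$

If $x$ is not an atom of $\sigma$, then $yQ(x+iy)\to0$ as $y\to0$. By (13), *a zero of $f$ at such a point is simple*.

Let $t_j$ be the zeros of $f$. Hadamard's factorization gives
$$-\operatorname{Im}\frac{f'(z)}{f(z)}=\sum_j\frac{y}{|z-t_j|^2},\tag{15}$$
so $|f(iy)|$ is nondecreasing for $y\ge0$. Put $L=|f'(i)/f(i)|$. If we centre the factorization at $i$ and use (15) together with $|(1-u)e^u|\le e^{|u|^2/2}$, we obtain
$$|f(z)|\le|f(i)|\exp\big(L|z-i|+\tfrac12L|z-i|^2\big).\tag{16}$$

Finally, *a real polynomial $\ell\not\equiv0$ of degree at most one is $\sigma$-minimal of every positive level $\kappa\ge\int|\ell|^p(1+t^2)^{-1}d\sigma$*. To see this, define $G_0$ by (12) with $f=\ell$, $a=0$ and the required $b$. Let $Q_0$ be any Cauchy transform of $h\sigma$. Division of the polynomial $G_0-\ell Q_0$ by $\ell$ gives $G_0-\ell Q_0=\ell S-a$ with a real constant $a$. Thus $\ell\,(Q_0+S)=G_0+a$.

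**§ 4.** We begin the proof of Theorem I with compactness.

*Let $\sigma_k\to\sigma$, and let $f_k$ be $\sigma_k$-minimal, with $f_k(i)\to\zeta\ne0$ and levels $\kappa_k\to\kappa\in(0,\infty)$. Then a subsequence converges to a $\sigma$-minimal function $f$ of level $\kappa$. If $f$ is not constant, we may also assume $Q_k\to Q$ and $G_k\to G$ off the real axis.*

We pass to subsequences without further mention. By (12) and Hölder's inequality, the measures $\eta_k=h_k\sigma_k$ satisfy $\sup_k\int(1+t^2)^{-N}d|\eta_k|<\infty$ for some $N$. Let $\eta$ be their vague limit, and write $Q_k=S_k+C_k$ as in (4). Then $C_k$ converges off the real axis to the corresponding integral for $\eta$.

For each fixed $k$ we have $C_k(iy)=O(y^{2N-1})$. Also $Q_k(iy)=O(y)$, by (13) and the monotonicity of $|f_k(iy)|$. Therefore $\deg S_k<2N$.

Let $M_k$ be the largest of $1$ and the moduli of the coefficients of $S_k$, and let $c_k=|G_k(i)|\ge\kappa_k$. Then $Q_k/M_k$ converges to a function $Q^*\not\equiv0$. Indeed, if $M_k\to\infty$, the limit is a nonzero polynomial; and if $M_k$ is bounded, we use the fact that $|Q_k(i)|=c_k/|f_k(i)|$ is bounded below. By Hurwitz's theorem $Q^*$ has no zeros for $y>0$. Evaluation at $i$ now shows that $c_k/M_k$ has a finite positive limit.

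The functions $G_k/c_k$ form a normal family in the upper half-plane, and their limit $G^*$ has no zeros there. Consequently $f_k=G_k/Q_k$ converges in the upper half-plane, and $f_k'(i)/f_k(i)$ is bounded. By (16), $f_k$ converges in the whole plane to a real entire function $f$.

In the limit, $f\eta=|f|^p\sigma$ and $|\eta|\le|f|^{p-1}\sigma$. Thus $\eta=h\sigma$ with $h$ associated with $f$. Moreover $\int|f|^p(1+t^2)^{-1}d\sigma\le\kappa$.

*First case:* $c_k$ is bounded. Then so is $M_k$. Hence $Q_k$ tends to a Cauchy transform $Q$ of $h\sigma$, and $G_k\to fQ$. This limit has imaginary part $\kappa$ at $i$, so $f$ is minimal of level $\kappa$.

*Second case:* $c_k\to\infty$. Then $\operatorname{Im}G^*(i)=0$, so $G^*=\pm1$, while $Q^*$ is a polynomial. Since $fQ^*$ is a nonzero constant and $f$ is entire, $f$ is constant. It is minimal of level $\kappa$ by the end of § 3.

**§ 5.** We turn to uniqueness. Let $\sigma$ be admissible, and let $f,g$ be $\sigma$-minimal functions of the same level $\kappa$ with $f(i)=g(i)$. Subscripts indicate the function to which a quantity belongs.

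By Hölder's inequality the integral
$$K_{fg}(z)=\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)fh_g\,d\sigma$$
converges. It satisfies $|K_{fg}(z)|\le C(1+|z|^2)/|y|$, and $K_{fg}(iy)=o(y)$ as $y\to\infty$. By § 3 the functions
$$S_{fg}=fQ_g-K_{fg},\qquad S_{gf}=gQ_f-K_{gf}$$
are real entire and of bounded type in both half-planes.

Since $fQ_g\cdot gQ_f=G_fG_g$, at each nonreal point at least one of the inequalities
$$|fQ_g|\le|G_f|^{1/p}|G_g|^{1/q},\tag{17$_1$}$$
$$|gQ_f|\le|G_g|^{1/p}|G_f|^{1/q}\tag{17$_2$}$$
holds. We claim that, after interchanging $f$ and $g$ if necessary,
$$fQ_g=a+bz+K_{fg},\qquad a,b\in\mathbb R,\qquad|b|\le b_f^{1/p}b_g^{1/q}.\tag{18}$$
For this it suffices to know that $S_{fg}$ is a polynomial and that $(17_1)$ holds at a sequence of points $iy$ with $y\to\infty$. Dividing $(17_1)$ by $y$ then gives both the degree and the bound on $b$.

*First case:* one of the two inequalities, say $(17_1)$, holds at $iy$ for all large $y$. Then $S_{fg}(iy)=O(y)$, and $S_{fg}$ is a polynomial by Krein's theorem.

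*Second case:* each inequality fails along some sequence $iy\to i\infty$. Then each also holds along some such sequence. By (13) and (14), $f$ and $g$ have the same exponential type. So $S_{fg}$ and $S_{gf}$ have exponential type zero, by Krein's theorem. From (13), $(17_1)$ and $(17_2)$ we get
$$\min(|S_{fg}(z)|,|S_{gf}(z)|)\le C(1+|z|^2)/|y| .$$
Subtract from each of the two functions its Taylor polynomial of degree one at the origin, and divide by $z^2$. The resulting entire functions, multiplied by a small constant, satisfy the hypothesis of de Branges' lemma. Thus $S_{fg}$ or $S_{gf}$ is a polynomial, and (18) follows in this case too.

Now put $z=i$ in (18). Since $f(i)=g(i)$, the left side equals $G_g(i)$. Taking imaginary parts, and applying Hölder's inequality on $\mathbb R\cup\{\infty\}$, we find
$$\kappa=b+\int\frac{fh_g\,d\sigma}{1+t^2}\le\Big(b_f+\int\frac{|f|^pd\sigma}{1+t^2}\Big)^{1/p}\Big(b_g+\int\frac{|g|^pd\sigma}{1+t^2}\Big)^{1/q}=\kappa .$$
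So equality holds. If $p>1$, this forces $f=g$ almost everywhere with respect to $\sigma$, and therefore $f\equiv g$.

If $p=1$, equality gives $fh_g=|f|$ almost everywhere, so $fg\ge0$ on the support of $\sigma$. All zeros of $f$ and $g$ are simple. Hence the two functions have the same zeros in the interior of the support.

Suppose that the support is a half-line, say $[c,\infty)$. Then $G_f$ is strictly increasing on $(-\infty,c)$ and vanishes at each zero of $f$ there. If $f(c)=0$, then $G_f(x)\to0$ as $x\uparrow c$, because $c$ is not an atom. So $f$ has at most one zero in $(-\infty,c]$, and the same is true of $g$.

For either kind of support, Hadamard's theorem now gives $f/g=e^{sz}A/B$, where $s$ is real and $A,B$ are real polynomials of degree at most one. The function $e^{sz}$ is of bounded type, so $s=0$. Then $A(i)=B(i)$, whence $A=B$ and $f\equiv g$.

Together with § 4, uniqueness proves the convergence statement of Theorem I.

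**§ 6.** To complete Theorem I we must prove existence. By § 4, applied to the restrictions of $\sigma$ to $[-k,k]$, we may assume that $\sigma$ has compact infinite support.

Let $\ell$ be the real polynomial of degree at most one with $\ell(i)=\zeta$. For $n\ge1$ and $0\le\lambda<\infty$, let $m_n(\lambda)$ be the minimum of
$$\int\frac{|F|^pd\sigma}{1+t^2}+\lambda|a_n|^p$$
over the real polynomials $F=a_nt^n+a_{n-1}t^{n-1}+\cdots$ with $F(i)=\zeta$. If $\kappa\ge m_1(0)$, then $\ell$ is the required function, by § 3.

Let $\kappa<m_1(0)$. The competing polynomials have the form $\ell-(1+t^2)u$, so Weierstrass' theorem gives $m_n(0)\to0$. For $n\ge2$, the function $m_n(\lambda)$ is continuous and tends to $m_{n-1}(0)$ as $\lambda\to\infty$. Therefore $m_n(\lambda)=\kappa$ for some $n\ge2$ and some $\lambda$.

Let $F$ be a corresponding minimizer. Regard $\lambda$ as a mass at infinity, where the value of $F$ is $a_n$. Duality gives an associated function $h$ and a number $h_\infty$, with $h_\infty a_n=|a_n|^p$, such that
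$$\int hu\,d\sigma+\lambda h_\infty u_{n-2}=0\qquad\text{for all }u=u_{n-2}t^{n-2}+\cdots .$$
We have $(F(t)-F(z))/(t-z)=a_nt^{n-1}+(a_nz+a_{n-1})t^{n-2}+\cdots$. Hence
$$F(z)\int\frac{h\,d\sigma}{t-z}=\int\frac{|F|^pd\sigma}{t-z}+\lambda|a_n|^pz+\text{a real constant}.$$
So $F$ is minimal of level $m_n(\lambda)=\kappa$, and Theorem I is proved.

**§ 7.** We return to polynomials and prove Theorem II. Put
$$\mu_r(B)=\mu(x_0+rB)/m(r),\qquad d\sigma=\omega c_\pm|t|^{\omega-1}dt\quad(\pm t>0).$$
The measure $\sigma$ is admissible, and by (5) $\mu_r$ tends to it vaguely as $r\to0$. Condition (5) also shows that $x_0$ is not an atom, and that for some constant $D$
$$\mu([x_0-2r,x_0+2r])\le D\,\mu([x_0-r,x_0+r])\qquad(r>0).$$
Hence $\mu_r([-2^j,2^j])\le CD^j$ for small $r$, and $\mu_r\to\sigma$ in the sense of § 2.

Fix a number $\kappa$, depending only on $p$ and the type, such that
$$0<\kappa<\kappa_*=\inf_\theta\int\frac{|\cos\theta+t\sin\theta|^p}{1+t^2}\,d\sigma\le\infty .$$
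Let $F_\theta$ be the $\sigma$-minimal function of level $\kappa$ with $F_\theta(i)=e^{i\theta}$. It depends continuously on $\theta$ by Theorem I.

The function $F_\theta$ is not a polynomial. Degree at least two is excluded by the convergence of the integral in (12), and degree at most one by $\kappa<\kappa_*$. Being of bounded type, it cannot be a polynomial times $e^{sz}$ with real $s\neq0$ either. So it has infinitely many zeros, and these are real and simple by § 3.

By (3), the polynomial
$$f_{n,r}(z)=P_n(x_0+rz)/|P_n(x_0+ir)|$$
is $\mu_r$-minimal. Its level is
$$\kappa_n(r)=\int\frac{|f_{n,r}|^pd\mu_r}{1+t^2},$$
which is continuous in $r$. By (2) and Hölder's inequality, $f_{n,r}$ minimizes this integral among real polynomials of degree at most $n$ with the same value at $i$. As in § 6, it follows that $\kappa_n(r)\to0$ when $r$ is fixed and $n\to\infty$.

If instead $n$ is fixed and $r\to0$, then $f_{n,r}$ tends to $\pm1$ or to $\pm z$, since a zero at $x_0$ is simple. Hence $\liminf_{r\to0}\kappa_n(r)\ge\kappa_*>\kappa$.

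For large $n$, therefore, the equation $\kappa_n(r)=\kappa$ has a least root $r_n$, and $r_n\to0$. Along every subsequence on which $e^{i\theta_n}\to e^{i\theta}$, Theorem I gives $f_{n,r_n}\to F_\theta$. This proves (6).

Now let $x_0$ be the least point of the support, and let $P_n$ minimize (1). Normalize $m$ so that $c_+=1$. Let $\tilde\mu$ be the even measure whose image under $s\mapsto x_0+s^2$ is $\mu$. It is of type $(2\omega,\frac12,\frac12)$ at the origin.

The polynomial $P_n(x_0+s^2)$ is extremal of order $2n$ for $\tilde\mu$, because odd powers of $s$ are annihilated by symmetry. It is real on the imaginary axis, and $F_\pi=-F_0$. So (6), applied to these even orders, gives
$$P_n(x_0+r_n^2z^2)/P_n(x_0-r_n^2)\to F_0(z).$$
The limit is even and has only simple zeros, so $F_0(0)\ne0$. We obtain (7) with $\rho_n=r_n^2$ and $J(z)=F_0(\sqrt z)/F_0(0)$.

R e m a r k. Since $J$ does not depend on $\mu$, it can be read off from any one example. Up to a change of scale, it is the Bessel function $z^{-(\omega-1)/2}J_{\omega-1}(\sqrt z)$ for $p=2$, and $\sin\sqrt z/\sqrt z$ for $p=\omega=1$. In every case, the ratios of the distances of the first zeros of $P_n$ from $x_0$ have universal limits. At the edge of a gap, such as the inner end points in [2], formula (6) applies with $c_-=0$ or $c_+=0$.

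**§ 8.** Under the hypothesis of Theorem III we take $m(r)=wr$, so that $d\sigma=dt$. We shall find the functions $F_\theta$ explicitly.

Let $f(z)=\cos u$, where $u=\tau z+\phi$ with $\tau>0$ and $\phi$ real. The associated function has a Fourier series $h=\sum e_j\cos ju$ over odd $j>0$, with real square-summable coefficients. The function
$$Q(z)=\pi i\sum e_je^{iju}\qquad(y>0)$$
is a Cauchy transform of $h\,dt$, since its imaginary part is $\pi$ times the Poisson integral of $h$.

The product $G=fQ$ is a power series in $e^{2iu}$ with square-summable coefficients. Its imaginary part is therefore the Poisson integral of its boundary values $\pi|f|^p$. Thus $f$ is minimal, with $b=0$, and so are its nonzero real multiples. We note for later use that
$$G\ \text{has period }\pi/\tau,\qquad\arg G(i\infty)=\pi/2 .\tag{19}$$

Consider now the functions
$$\cos\theta\,\frac{\cos\tau z}{\cosh\tau}+\sin\theta\,\frac{\sin\tau z}{\sinh\tau}\qquad(0<\tau<\infty).$$
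They all take the value $e^{i\theta}$ at $i$. Their level is continuous in $\tau$ and tends to $0$ as $\tau\to\infty$. By Fatou's lemma, its lower limit as $\tau\to0$ is at least $\kappa_*$. So one of them has level $\kappa$, and by Theorem I it is $F_\theta$.

Every subsequence of $f_{n,r_n}$ thus contains another which converges to a function $A\cos(\tau z+\phi)$ with $A\ne0$ and $\tau>0$. By Hurwitz's theorem the zeros $x_n$ and $x_n+d_n$ exist. Along a further subsequence their rescaled positions tend to adjacent zeros of this cosine. Hence
$$d_n/r_n\to\pi/\tau\tag{20}$$
along it, and (8) follows.

**§ 9.** Next we prove (9) and (10). We may assume $x_0=0$.

By duality, some function associated with $R_n$ annihilates, with respect to $\mu$, all polynomials $tu(t)$ with $\deg u\le n-1$. In particular $R_n$ is extremal of order $n$ for $t^2\mu$. This measure satisfies (5) with $m(r)=wr^3$, and its limit measure is $t^2dt$.

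Let $r_n$ be the corresponding scale from § 7, and put $\mu_n(B)=\mu(r_nB)/(wr_n)$. Let $f_n=R_n(r_nz)/|R_n(ir_n)|$, with associated function $h_n$. Along a subsequence, $f_n$ tends to a transcendental $t^2dt$-minimal function $f$, of type $\tau$ say, and $G_n\to G$.

The orthogonality just noted gives
$$v(z)\int\frac{h_nt\,d\mu_n}{t-z}=\int\frac{vh_nt\,d\mu_n}{t-z}\qquad(\deg v\le n).\tag{21}$$
Since also $\int h_nt\,d\mu_n=0$, we get
$$G_n(z)=f_n(z)\int\frac{h_nt^2d\mu_n}{t-z}=z\int\frac{t\,|f_n|^pd\mu_n}{t-z}.$$

The masses $\Lambda_n=\int|f_n|^pd\mu_n$ are bounded, because the part outside $[-1,1]$ is at most twice the level. We may suppose that $\Lambda_n\to\Lambda=b+\int|f|^pdt$, where $b\ge0$ is the mass escaping to infinity. Then
$$\frac{G(z)}z=b+\int\frac{t\,|f|^pdt}{t-z}\to\Lambda\qquad(z=iy,\ y\to0).$$
As $f\in L^p(\mathbb R)$ and $f\not\equiv0$, we have $\tau>0$. We also have
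$$\lambda_n/(wr_n)=\Lambda_n/|f_n(0)|^p.\tag{22}$$

It follows that $f(0)\ne0$. For otherwise (22) would tend to infinity, and $f_n$ would have a zero $t_n\to0$. But the polynomial $f_n(t)/(t-t_n)$ has bounded norm in $L^p(\mu_n)$, and its value at $0$ tends to $f'(0)\neq0$. This would contradict the minimality of $\lambda_n$.

Let $k\in L^p(\mathbb R)$ be real entire of exponential type less than $\tau$. By § 3,
$$W(z)=k(z)Q(z)-z\int\frac{kh\,t\,dt}{t-z}$$
is entire and of bounded type in both half-planes. By (14) and dominated convergence, $W(iy)=o(y)$ as $y\to\infty$. So $W$ is constant, and letting $y\to0$ shows that $W=0$. Dividing by $z$ and letting $z=iy\to0$, we obtain
$$k(0)\Lambda/f(0)=\int kh\,dt .$$

This identity extends to functions of type $\tau$: apply it to $k(st)$ and let $s\uparrow1$. The choice $k=f$ then gives $\Lambda=\int|f|^pdt$. Hölder's inequality now shows that $f/f(0)$ has the least $L^p$ norm among real entire functions of type at most $\tau$ with value $1$ at the origin. Complex competitors may be replaced by $(k(z)+\overline{k(\bar z)})/2$. Therefore
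$$f(z)/f(0)=\varphi_p(\tau z/\pi),\qquad\lambda_n/(wr_n)\to\pi E_p/\tau .$$
This proves (9). It also shows that $\varphi_p$ has infinitely many zeros, all real, and that $\log|\varphi_p(iy)|=\pi y+o(y)$.

For (10), let $r_n,\mu_n,f_n,h_n,Q_n$ refer once more to $P_n$. Pass to a subsequence on which $f_n$ tends to a cosine $f$ of type $\tau$, and $Q_n\to Q$. Put
$$k_n(z)=R_n(r_nz),\qquad\ell_n=\lambda_n/(wE_pr_n).$$
Then $\int|k_n|^pd\mu_n=E_p\ell_n$ and $k_n(\ell_nz)\to\varphi_p(z)$. In view of (20), we must show that $\ell_n\to\pi/\tau$.

Divide $f_n$ by the two linear factors belonging to its adjacent zeros around $0$. The quotient is bounded away from zero at the origin and has bounded norm in $L^p(\mu_n)$. So $\ell_n$ is bounded above.

By (3), $k_nQ_n$ is a Cauchy transform of $k_nh_n\mu_n$. By Hölder's inequality, $\int|k_nh_n|(1+t^2)^{-1}d\mu_n$ is bounded. In (4) with $N=1$, the polynomial $S$ has degree at most one and is determined by the value at $i$. Since $|k_n(i)|\ge k_n(0)=1$, this yields
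$$|k_n(z)Q_n(z)|\le C|k_n(i)|\,(1+|z|^2)/y\qquad(y>0).\tag{23}$$
Thus $k_n/k_n(i)$ is locally bounded in the upper half-plane, and $k_n'(i)/k_n(i)$ is bounded. By (15), the number of zeros of $k_n$ in $[-1,1]$ is bounded. Hence $\ell_n$ stays away from $0$.

We may now suppose that $\ell_n\to\ell\in(0,\infty)$, so that $k_n\to k=\varphi_p(\,\cdot\,/\ell)$. Then (23) and (14) give $\pi/\ell\le\tau$.

For the opposite inequality, let $\tilde h_n$ be the function associated with $k_n$ for which (21) holds. Applying (21) to $v=f_n$ and to $v=k_n$, we find
$$U_n(z):=\int\frac{f_n\tilde h_nt\,d\mu_n}{t-z}=\frac{f_n(z)}{k_n(z)}\int\frac{t\,|k_n|^pd\mu_n}{t-z}.$$
The right side is uniformly bounded near $i$. The integrals $\int|f_n\tilde h_nt|(1+t^2)^{-2}d\mu_n$ are bounded by Hölder's inequality. In (4) with $N=2$, the polynomial $S$ has degree at most three and is determined by $U_n(i)$ and $U_n'(i)$. Hence $|U_n(iy)|\le Cy^3$ for $y\ge1$.

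At $z=iy$, $y\ge1$, the last integral above has real part
$$\int\frac{t^2|k_n|^pd\mu_n}{t^2+y^2}\ge\frac c{y^2}.$$
Consequently $|f(iy)/k(iy)|\le Cy^5$, and $\tau\le\pi/\ell$. Theorem III is proved.

**§ 10.** It remains to deduce Theorem IV. Let $\Gamma_n$ be the Cauchy integral of the probability measure $\mathrm{const}\cdot|P_n|^p\mu$, and let $\Gamma$ be that of $\nu$. Denote by $\pi\xi_n$ and $\pi\xi$ the boundary values of their arguments, so that $0\le\xi_n,\xi\le1$.

The argument of such a function is the Poisson integral of its boundary values. Hence $\xi_n\to\xi$ weak-star in $L^\infty(\mathbb R)$ along the subsequence which defines $\nu$. We must show that $\xi=\frac12$ almost everywhere on the set $\Sigma$ where $\mu$ has a finite positive derivative.

Since $P_n$ minimizes (1), the constant in (3) vanishes. So for $x_0\in\Sigma$, the function $G$ of $f_{n,r_n}$ is a positive multiple of $\Gamma_n(x_0+r_nz)$. By § 4, along subsequences it converges to a function $G$ belonging to a cosine $f$.

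This limit is the function constructed in § 8. Indeed, two choices of $Q$ differ by a polynomial $S$. Then $f(iy)S(iy)=O(y)$ by (13), and so $S=0$.

By (19), the boundary argument of this $G$ has mean $\pi/2$ between adjacent zeros of $f$. Let $I_n(x_0)$ be the interval between the adjacent zeros of $P_n$ enclosing $x_0$. We conclude that $I_n(x_0)$ shrinks to $x_0$, and that the mean $\varepsilon_n(x_0)$ of $\xi_n-\frac12$ over it tends to $0$.

Let $A\subset\Sigma$ be bounded and measurable. On an interval $I$ between adjacent zeros, replace the indicator function of $A$ by its mean $|A\cap I|/|I|$. This changes its integral against $\xi_n-\frac12$ by at most $|A\cap I|\,(1-|A\cap I|/|I|)$. Summing over these intervals, we get
$$\Big|\int_A\big(\xi_n-\tfrac12\big)\,dt\Big|\le\int_A\Big(|\varepsilon_n(t)|+1-\frac{|A\cap I_n(t)|}{|I_n(t)|}\Big)dt,$$
where the integrand is read as $1$ beyond the extreme zeros. The integrand is bounded, and by Lebesgue's density theorem it tends to $0$ almost everywhere on $A$. Thus $\int_A(\xi-\frac12)\,dt=0$ for every such $A$, which is the first assertion.

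In the case of two intervals, $\xi=\frac12$ almost everywhere on the support, $\xi=0$ to the left of $-1$, and $\xi=1$ to the right of $1$. In the gap, $\Gamma$ is real and increasing. So for some $\gamma\in[\alpha,\beta]$ we have $\xi=1$ on $(\alpha,\gamma)$ and $\xi=0$ on $(\gamma,\beta)$. These values of the argument, together with $\Gamma(z)\sim-1/z$, determine the function:
$$\Gamma(z)=-\frac{z-\gamma}{\sqrt{(z^2-1)(z-\alpha)(z-\beta)}} .$$
This gives (11). For one particular $\gamma$, the reciprocal of the density (11) is, up to a constant factor, the weight which appears in the exact Bernstein relation in § 5 of [2].

## References

[1] A. Korkine, G. Zolotareff, *Sur un certain minimum*, Nouv. Ann. Math. (2) 12 (1873), 337–355.

[2] N. Akhiezer, *A generalization of a minimal problem of Korkin–Zolotarev kind*, Comm. Kharkov Math. Soc. (1936); English translation, arXiv:1401.5642.

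[3] D. S. Lubinsky, E. B. Saff, *Strong asymptotics for $L_p$ extremal polynomials $(1<p\le\infty)$ associated with weights on $[-1,1]$*, in Lecture Notes in Math. 1287, Springer, 1987.

[4] G. Alpan, M. Zinchenko, *A four-way Szegő theorem for $L^p$ extremal polynomials on subsets of $\mathbb R$*, arXiv:2608.17321.

[5] A. Kroó, F. Peherstorfer, *Asymptotic representation of $L_p$-minimal polynomials, $1<p<\infty$*, Constr. Approx. 25 (2007), 29–39; *Asymptotic representation of weighted $L_\infty$- and $L_1$-minimal polynomials*, Math. Proc. Cambridge Philos. Soc. 144 (2008), 241–254.

[6] E. Levin, D. S. Lubinsky, *$L_p$ Christoffel functions, $L_p$ universality, and Paley–Wiener spaces*, J. Anal. Math. 125 (2015), 243–283.

[7] B. Buchecker, B. Eichinger, *Scaling limits of Chebyshev polynomials at a hard edge*, arXiv:2611.16580.

[8] D. S. Lubinsky, *A new approach to universality limits involving orthogonal polynomials*, Ann. of Math. 170 (2009), 915–939.

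[9] B. Eichinger, M. Lukić, B. Simanek, *An approach to universality using Weyl $m$-functions*, arXiv:2108.01629.

[10] B. Eichinger, M. Lukić, H. Woracek, *Necessary and sufficient conditions for universality limits*, arXiv:2409.18045.

[11] L. de Branges, *Hilbert Spaces of Entire Functions*, Prentice-Hall, 1968.

[12] O. F. Brevig, A. Chirre, J. Ortega-Cerdà, K. Seip, *Point evaluation in Paley–Wiener spaces*, J. Anal. Math. 153 (2024), 595–670.

[13] C. Remling, *The absolutely continuous spectrum of Jacobi matrices*, Ann. of Math. 174 (2011), 125–171.

[14] B. Ya. Levin, *Lectures on Entire Functions*, Amer. Math. Soc., 1996.
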